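\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}

\title[The isomorphism problem for surfaces]{Undecidability of the isomorphism problem for smooth projective surfaces in transcendence degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether two smooth projective rational surfaces over $\overline{\Q(t)}$ are isomorphic, even if one of them is fixed. The same therefore holds over $\mathbf C$, and over every algebraically closed field of characteristic zero other than $\Qb$. The proof rests on a construction of surface automorphisms with prescribed derivatives at two points, and on a rigidity statement obtained by reduction to an anticanonical surface in characteristic $5$.
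\end{abstract}

\maketitle

\section{Introduction}

In this paper a projective variety is given to an algorithm as a list of homogeneous equations with coefficients in an explicit finitely generated extension of $\Q$. Isomorphisms are taken over an algebraically closed field $k$ containing the coefficients. We begin with the history of the problem and then state our result, Theorem \ref{main}.

\subsection{The Isomorphism Problem.}
According to Poonen \cite{Po11}, the following question was put to him by Totaro in 2007. It is discussed in \cite{Po14} and \cite{Ya21}, where the ground field is $\Qb$.

\begin{problem}\label{Iso}
Is there an algorithm which decides whether two given projective varieties over $k$ are isomorphic? Is there one at least for smooth surfaces?
\end{problem}

\begin{remark}\label{Known}
(1) Algorithms exist for smooth curves and for varieties of general type (see \cite{Po14}, \cite{Ya21}). Yasuda \cite{Ya21} found algorithms over $\Qb$ for one-dimensional projective schemes, for smooth varieties with big canonical or anticanonical class, and for K3 surfaces with finite automorphism group.

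(2) For smooth varieties, the existence of an isomorphism of degree at most a given bound can be decided (Truong \cite{Tr18}, see also \cite{Ya21}). The difficulty is thus to bound the degree.

(3) In the negative direction, Poonen \cite{Po11} proved that one cannot decide whether some automorphism of a variety carries a given point into a given subvariety.
\end{remark}

\subsection{From orbits to isomorphism classes.}
Suppose that we blow up a variety $S$ along two different centers. An automorphism of $S$ carrying one center to the other makes the two blow-ups isomorphic. Lesieutre \cite{Le18} and Dinh and Oguiso \cite{DO19} used blow-ups in a related way, to cut an automorphism group down to a stabilizer which is not finitely generated. To apply this idea to Problem \ref{Iso}, one has two things to do:

(I) Find a surface $S$ whose automorphisms have an undecidable orbit problem.

(II) Show that the blow-ups have no isomorphisms other than those coming from $S$.

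For (I) we use Cremona transformations fixing a plane cubic pointwise. Blanc \cite{Bl08} observed that several involutions of this kind become regular on one surface, because each fixes the base points of the others. Our transformations are not made regular, but their commutators are, for the same reason. Their derivatives at two points reproduce Mihailova's construction \cite{Mi58} of subgroups with undecidable membership problem.

Step (II) is delicate for a smooth rational surface, which may be blown down in infinitely many ways. When there is an anticanonical curve, one controls the blow-downs by restricting line bundles to it, as in Harbourne \cite{Ha85} and McMullen \cite{Mc07}. Our surfaces have no such curve, but we arrange that one appears after reduction modulo $5$.

\subsection{Statement of the Result.}

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic zero containing a transcendental element $t$. There are smooth projective rational surfaces $X$ and $X_n$ $(n\ge1)$, all defined over one finite extension of $\Q(t)$, with the following properties.

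(1) Equations of $X_n$ can be computed from $n$.

(2) The set of $n$ such that $X_n\simeq X$ over $k$ is not recursive.
\end{theorem}

Both questions of Problem \ref{Iso} thus have a negative answer over $\mathbf C$, and by Remark \ref{Known} the dimension cannot be lowered. All the $X_n$ are one-point blow-ups of a single surface. We do not settle the case of smooth surfaces over $\Qb$ (see Remark \ref{Final}).

Section 2 contains the group theory. In Section 3 we construct the Cremona transformations and the surface $S$. Section 4 concerns models of rational surfaces over a discrete valuation ring and is independent of the two sections before it. In Section 5 we carry out Step (II) and prove Theorem \ref{main}.

\section{A Mihailova group with unipotent generators}

We need a form of Mihailova's construction in which the generators are unipotent and only their commutators are used. We write $[a,b]=a^{-1}b^{-1}ab$.

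\begin{lemma}\label{Group}
Let $\ell\ge3$ be an integer and $P=\left(\begin{smallmatrix}1&\ell\\0&1\end{smallmatrix}\right)$. There are pairs $\mu_j=(u_{1j},u_{2j})\in{\rm SL}(2,\Z)^2$ $(1\le j\le m)$, a computable sequence $\gamma_n\in{\rm SL}(2,\Z)$ and a non-recursive set $H$ of positive integers such that:

(1) Each $u_{ij}$ is the conjugate of $P$ by a matrix congruent to $1$ modulo $\ell$, and $\gamma_n\equiv1$ modulo $\ell$.

(2) If $n\in H$, then $(1,\gamma_n)$ lies in the group $M_0$ generated by the commutators $[\mu_i,\mu_j]$.

(3) If $n\notin H$, then $(1,\gamma_n)$ does not lie in $M:=\langle\mu_1,\dots,\mu_m\rangle$.
\end{lemma}

\begin{proof}
By the Novikov--Boone theorem \cite[Chapter IV]{LS77}, there is a finitely presented group $G_0=\langle z_1,\dots,z_r\mid\mathcal R\rangle$ with unsolvable word problem. List the words in $z_1^{\pm1},\dots,z_r^{\pm1}$ as $w_1,w_2,\dots$, and let $H$ be the set of $n$ with $w_n=1$ in $G_0$. Put $G=G_0*\langle z_0\rangle$, with $z_0$ of infinite order.

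The matrix $P$ and its transpose $Q$ generate a free group of rank two. Hence the matrices $P_i=Q^iPQ^{-i}$ $(-1\le i\le r)$ are a basis of a free group $\Phi$. Let $w\mapsto\tilde w$ be the homomorphism from the free group on $z_0,\dots,z_r$ to $\Phi$ given by $\tilde z_i=[P_i,P_{-1}]$. We take $\gamma_n=[\tilde z_0,\tilde w_n]$, and for the $\mu_j$ we take all the pairs
$$(P_i,\ \tilde\rho^{-1}P_i\tilde\rho)\,,\qquad -1\le i\le r,\quad \rho\in\mathcal R\cup\{1\}\,.$$
Then (1) is clear.

The group $M_0$ contains $(\tilde z_i,\tilde z_i)$ and $(\tilde z_i,\tilde\rho^{-1}\tilde z_i\tilde\rho)$. So $N=\{w:(1,\tilde w)\in M_0\}$ is a normal subgroup containing every $[z_i,\rho]$. Modulo $N$ the relators are central, and so is every word which is trivial in $G$. This gives (2).

Finally define $\theta:\Phi\to G^{\Z}\rtimes\Z$ by sending $P_i$ $(i\ge0)$ to the sequence $(z_i^a)_{a\in\Z}$ and $P_{-1}$ to a shift by one place. For the right direction of the shift, $\theta(\tilde z_i)$ is the constant sequence $z_i$. Thus $\theta(\tilde w)=1$ if and only if $w=1$ in $G$. It follows that $\theta(u)=\theta(u')$ for all $(u,u')\in M$. If $n\notin H$, then $[z_0,w_n]\ne1$ in the free product $G$, which gives (3).
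\end{proof}

\section{Automorphisms with prescribed derivatives}

The goal of this section is Proposition \ref{Aut}, which carries out Step (I).

We embed $\Qb$ in $\Omega$, the completion of an algebraic closure of $\Q_5$. Let $C\subset\PP^2$ be the cubic $y^2=x^3-x+1$, with the flex $O$ at infinity as origin. Its reduction $\bar C$ modulo $5$ is smooth. The points
$$q_1=(0,6)\,,\qquad q_2=(0,-6)$$
are not on $C$, but they reduce to distinct points $\bar q_1,\bar q_2$ of $\bar C$. Call a point of $C(\Omega)$ {\it remote} if its reduction is neither $\bar q_1$ nor $\bar q_2$. This is an open condition in the $5$-adic topology. Let $T_i$ be the tangent space of $\PP^2$ at $q_i$.

On a blow-up of $\PP^2$, we write $h$ for the class of a line and $e_p$ for the total exceptional class of a center $p$. We identify $C$ with its strict transform.

\subsection{Transformations along a pencil of conics}

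Let $A=(a_1,\dots,a_4)$ consist of distinct points of $C$, no three collinear. The class $F=2h-\sum_{a\in A}e_a$ defines a conic bundle $\varphi:\Bl_A\PP^2\to\PP^1$. Its restriction to $C$ is a double cover, whose involution we denote by $\iota$.

We call $A$ {\it admissible} if the three singular fibers and the fibers through $q_1,q_2$ are five distinct fibers, each meeting $C$ in two distinct points. A general $A$ is admissible. Indeed, the fiber through $q_i$ is then a general conic through $q_i$, and a singular fiber meets $C$ in points such as $-a_1-a_2$ and $-a_3-a_4$. Let $\delta_i(A)\in\PP(T_i)$ be the tangent direction of the fiber through $q_i$, and put $\delta=(\delta_1,\delta_2)$.

Let $0\ne g\in H^0(C,6F|_C)$ have zero divisor $B$, and put $B'=\iota(B)$. We call $g$ {\it admissible} if $B+B'$ consists of $24$ distinct points, none of them in $A$ or on the five fibers above. In this case we set
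$$\kappa=6F-\sum_{b\in B}e_b\,,\qquad \kappa'=6F-\sum_{b\in B'}e_b\,.$$

Near a smooth fiber transversal to $C$ we use analytic coordinates $(s,\zeta)$, where $s$ is a coordinate on the base and $C=\{\zeta=0\}\cup\{\zeta=\infty\}$. We write $z(s)$ for the point $\zeta=\infty$.

\begin{lemma}\label{Map}
To admissible $A$ and $g$ there corresponds a birational self-map $c$ of $\PP^2$ with the following properties.

(1) In the coordinates above, $c(s,\zeta)=(s,\lambda(s)\zeta)$ with $\lambda(s)=g(z(s))/g(\iota z(s))$.

(2) It lifts to an isomorphism $\Bl_{A\cup B}\PP^2\to\Bl_{A\cup B'}\PP^2$ which is the identity on $C$.

(3) $c^*h=h+2\kappa$ and $c^*\kappa'=-\kappa$. Consequently $(c^{-1})^*h=h+2\kappa'$.
\end{lemma}

\begin{proof}
Contract one component in each singular fiber. We obtain a $\PP^1$-bundle $Z$ in which $C$ is a smooth bisection. Since $\mathcal O_Z(1)(-C)$ has degree $-1$ on the fibers, $Z$ is the bundle of one-dimensional quotients of $\mathcal E=(\varphi|_C)_*(\mathcal O_Z(1)|_C)$. A point of $C$ corresponds to evaluation at that point.

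Multiplication by $g$ is a map $\mathcal E\to\mathcal E(6)$, invertible outside $\varphi(B)$. It induces a birational self-map $c$ of $Z$ over $\PP^1$, which is biregular outside the fibers over $\varphi(B)$ and is the identity on $C$. In the basis given by the two evaluations it is diagonal, and this is (1).

At a point of $\varphi(B)$, we may choose the coordinates so that $\lambda$ has a simple zero. So $c$ is there the elementary transformation which blows up $b\in B$ and contracts the fiber to $\iota(b)$. The three points of $Z$ that we blow up to recover $\Bl_A\PP^2$ lie on $C$ and are fixed. This proves (2). It also shows that $c$ preserves each component of the three singular fibers, and that
$$c^*F=F\,,\qquad c^*e_{\iota(b)}=F-e_b\,.$$
Hence $c^*\kappa'=-\kappa$. The class $c^*h-h$ is orthogonal to those components, so it is a rational combination of $F$ and the $e_b$. It has intersection $2$ with each $e_b$ and $0$ with $C$. Therefore it equals $12F-2\sum e_b=2\kappa$.
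\end{proof}

\begin{lemma}\label{System}
Let $A$ be admissible, and for $i=1,2$ let $U_i$ be a unipotent automorphism of $T_i$ fixing $\delta_i(A)$. There is an $8$-dimensional subspace
$$V=V(A,U_1,U_2)\subset H^0(C,6F|_C)\,,$$
varying algebraically with $(A,U_1,U_2)$, such that:

(1) For admissible $g\in V$, the map $c$ fixes $q_i$ and has derivative $U_i$ there.

(2) If $U_1=U_2=1$, then $V$ contains $H^0(\PP^1,\mathcal O(6))$.

(3) Let $K$ be an algebraically closed field over which $A,U_1,U_2$ are defined, and let $g\in V$ be generic over $K$. Then $g$ is admissible, and an integral combination $\sum_{b\in B}m_bb$ belongs to $C(K)$ only if all the $m_b$ are equal.
\end{lemma}

\begin{proof}
Write the double cover as $w^2=f(s)$ with $\deg f=4$, in such a way that $s_i=\varphi(q_i)$ is finite. Then
$$g=g_+(s)+g_-(s)w\,,\qquad \lambda=\frac{g_++g_-w}{g_+-g_-w}\,,$$
with $\deg g_+\le6$ and $\deg g_-\le4$. If $g$ is admissible and $g_-(s_i)=0$, then $\lambda(s_i)=1$. So $c$ fixes $q_i=(s_i,\zeta_i)$, with derivative
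$$\partial_\zeta\mapsto\partial_\zeta\,,\qquad
\partial_s\mapsto\partial_s+2\zeta_iw(z(s_i))\frac{g_-'(s_i)}{g_+(s_i)}\,\partial_\zeta\,.$$
As $\zeta_iw(z(s_i))\ne0$, this derivative equals $U_i$ for exactly one value $\nu_i$ of the fraction. We define $V$ by the four independent conditions
$$g_-(s_i)=0\,,\qquad g_-'(s_i)=\nu_ig_+(s_i)\qquad(i=1,2)\,.$$
Then (1) and (2) hold.

Every $g_+$ occurs in some element of $V$, and $V$ contains the products of $(s-s_1)^2(s-s_2)^2$ with $1,s,s^2,w$. Hence $V$ has no base points and maps $C$ birationally onto its image. By the monodromy theorem for hyperplane sections \cite[Chapter III, \S1]{ACGH}, the twelve zeros of a generic $g$ are distinct and their Galois group over $K(g)$ is the full symmetric group. So no zero is defined over $K$ and no two lie in one fiber, and $g$ is admissible.

The vectors $(m_b)$ with $\sum m_bb\in C(K)$ span a proper subspace of $\Q^{12}$. This subspace is stable under permutations and contains $(1,\dots,1)$. It is therefore the line through that vector.
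\end{proof}

\begin{lemma}\label{Four}
For every nonzero $(m_1,\dots,m_4)\in\Z^4$, the rational map
$$C^4\dashrightarrow\PP(T_1)\times\PP(T_2)\times C\,,\qquad A\mapsto\Big(\delta(A),\ \sum m_ia_i\Big)$$
is dominant.
\end{lemma}

\begin{proof}
First let all $m_i=1$. It suffices to prove dominance on the locus where $a_1,a_2,q_1$ are collinear. At a general point of this locus $\delta$ is defined, and $\delta_1$ is the direction of the line $a_1a_2$. Fix such a general line, defined over an algebraically closed field $K$, and let $(a_3,a_4)$ be generic over $K$.

The conics through $a_1,a_2,q_2$ define a quadratic Cremona transformation. So the conic through these points and $a_3,a_4$ is a generic member of this net, and $\delta_2$ is transcendental over $K$. The conic meets $C$ in four further points $z_1=a_3$, $z_2=a_4$, $z_3,z_4$. Any two of them determine the conic, and hence form a generic point of $C^2$. If $z_1+z_2$ were algebraic over $K(\delta_2)$, then every $z_i+z_j$ with $i\ne j$ would be so too, and therefore also $z_1$ and $z_2$. This is impossible, and the first case follows.

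In general, consider the vectors $(m_i)$ for which $\sum m_ia_i$ is algebraic over the field generated by $\delta$. They span a subspace of $\Q^4$ of dimension at most $2$. It is stable under permutations and does not contain $(1,1,1,1)$, so it is zero.
\end{proof}

\subsection{Choice of the base points}

We shall use the following form of N\'eron's specialization theorem.

\begin{lemma}\label{Neron}
Let $\mathcal V$ be an irreducible variety over $\Qb$, and let $p_1,\dots,p_N:\mathcal V\to C$ be morphisms. Every $5$-adic neighborhood of a generic point in $\mathcal V(\Omega)$ contains a point $\tau\in\mathcal V(\Qb)$ such that the $p_i(\tau)$ satisfy only those integral linear relations that the $p_i$ satisfy.
\end{lemma}

\begin{proof}
After shrinking, $\mathcal V$ is finite and \'etale over an open subset of $\mathbf A^d$. Choose a number field $k_0$ over which everything is defined and such that the image of the neighborhood, which is open, contains a point of $k_0^d$.

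N\'eron's theorem \cite[\S11.1]{Se97} says that, for an abelian variety over $k_0(t_1,\dots,t_d)$, specialization of rational points is injective outside a thin subset of $k_0^d$. Apply it to the Weil restriction of $C$ from $k_0(\mathcal V)$. Outside another thin set the fiber of $\mathcal V$ is a single closed point, at which specialization on $C(k_0(\mathcal V))$ is then injective. The complement of a thin set is dense in $k_0^d$ for any given place \cite[Theorem 3.5.3]{Se92}, and the lemma follows.
\end{proof}

\begin{proposition}\label{Data}
For a suitable $\ell$ in Lemma \ref{Group}, there are bases of $T_1,T_2$ and admissible pairs $(A_j,g_j)$ $(1\le j\le m)$, all defined over $\Qb$, such that:

(1) The map $c_j$ attached to $(A_j,g_j)$ fixes $q_1,q_2$, and its pair of derivatives there is $\mu_j$.

(2) The sets $A_j\cup B_j\cup B_j'$ are pairwise disjoint.

(3) All points of $\Sigma:=\bigcup_j(A_j\cup B_j)$ are remote.

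(4) The integral linear relations among the points of $\Sigma$ are generated by the $m$ relations $6\sum_{a\in A_j}a+\sum_{b\in B_j}b=0$.
\end{proposition}

\begin{proof}
We first make the choices over $\Omega$. By Lemma \ref{Four}, there is an admissible quadruple $A^0$ of remote points at which $\delta$ is smooth. By Lemma \ref{System} (2), $V(A^0,1,1)$ contains a section with remote zeros. Hence there are a $5$-adic neighborhood $\mathcal N$ of $A^0$ and $\epsilon>0$ with the following property. Each $A\in\mathcal N$ is admissible, consists of remote points and is a smooth point of $\delta$; and whenever $\|U_i-1\|<\epsilon$, the sections with remote zeros form a nonempty open subset of $V(A,U_1,U_2)$.

The set $\delta(\mathcal N)$ is open. Choose bases of $T_1,T_2$ whose eight coordinates are algebraically independent over $\Q$ and whose first vectors give a point of $\delta(\mathcal N)$. View $u_{ij}$ as an automorphism of $T_i$, and let $\xi^j\in\PP(T_1)\times\PP(T_2)$ be the pair of fixed lines of $u_{1j},u_{2j}$. This is a generic point over $\Qb$. Take for $\ell$ a large power of $5$. By Lemma \ref{Group} (1), we then have $\|u_{ij}-1\|<\epsilon$ and $\xi^j\in\delta(\mathcal N)$ for all $i,j$.

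Let $K_0\subset\Omega$ be the algebraic closure of the field generated by the eight coordinates. We define countable algebraically closed fields $K_j\subset\Omega$ inductively. Choose $A_j\in\mathcal N\cap\delta^{-1}(\xi^j)$ of transcendence degree $2$ over $K_{j-1}$. Then choose $g_j\in V(A_j,u_{1j},u_{2j})$ with remote zeros and generic over $\overline{K_{j-1}(A_j)}$. Both choices are possible, because on a smooth variety the points that are generic over a countable field are $5$-adically dense. Let $K_j=\overline{K_{j-1}(A_j,g_j)}$.

Properties (1) and (3) hold by construction. The point $A_j$ is generic in $C^4$ over $\Qb$. If a nontrivial integral combination of its four points were in $C(K_{j-1})$, then by Lemma \ref{Four} its transcendence degree over $K_{j-1}$ would be at most $1$. So there is no such combination. Together with Lemma \ref{System} (3), this shows that the points of $A_j\cup B_j\cup B_j'$ lie in $C(K_j)\setminus C(K_{j-1})$, and (2) follows.

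The relations listed in (4) hold because $B_j\sim6F|_C$ for the pencil through $A_j$. Given any relation, consider the largest $j$ occurring in it. By Lemma \ref{System} (3), we can remove $B_j$ by subtracting a multiple of the $j$-th listed relation. The coefficients of $A_j$ then vanish as well, and (4) follows by induction.

Finally, regard the bases, the $A_j$, the $g_j$ and the ordered sets $B_j$ as the generic point of a variety over $\Qb$. Admissibility, (1) and (2) hold on a dense Zariski open subset, and (3) is $5$-adically open. Lemma \ref{Neron} gives an algebraic point at which (4) holds too.
\end{proof}

\subsection{The surface $S$}

Fix data as in Proposition \ref{Data} and put $S=\Bl_\Sigma\PP^2$. Let $\Gamma$ be the group of automorphisms of $S$ which fix $C$ pointwise.

\begin{proposition}\label{Aut}
Every element of $\Gamma$ fixes $q_1$ and $q_2$. The homomorphism $\Delta:\Gamma\to{\rm GL}(T_1)\times{\rm GL}(T_2)$ given by the derivatives satisfies
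$$M_0\subset\Delta(\Gamma)\subset M\,.$$
\end{proposition}

\begin{proof}
For $I\subset\{1,\dots,m\}$, let $S_I$ be defined like $S$, with $B_j$ replaced by $B_j'$ for $j\in I$. On $S_I$, we write $\kappa_j$ for the class $\kappa$ of the $j$-th pair if $j\notin I$, and for its class $\kappa'$ if $j\in I$. Since $c_j$ fixes the centers belonging to the other indices, it gives an isomorphism $S_I\to S_{I\cup\{j\}}$ whenever $j\notin I$. Thus, for $i\ne j$,
$$[c_i,c_j]:\ S\to S_{\{j\}}\to S_{\{i,j\}}\to S_{\{i\}}\to S$$
belongs to $\Gamma$. It fixes $q_1,q_2$ with derivatives $[\mu_i,\mu_j]$. It remains to prove that $\Gamma\subset\langle c_1,\dots,c_m\rangle$.

We claim that a birational morphism $\rho:S_I\to\PP^2$ such that
$$L:=\rho^*h=h+\sum_js_j\kappa_j\qquad(s_j\in\Z)$$
is a word in the $c_j^{\pm1}$ followed by a linear map. We use induction on the degree $L\cdot h=1+12\sum s_j$. Each $s_j$ is the intersection number of $L$ with an exceptional curve, so $s_j\ge0$. If all $s_j$ vanish, then $\rho$ is linear. Otherwise
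$$1=L^2=L\cdot h+\sum_js_j\,L\cdot\kappa_j$$
shows that $L\cdot\kappa_j<0$ for some $j$. Transport $\rho$ by $c_j$ or $c_j^{-1}$ to the surface $S_{I'}$, where $I'$ differs from $I$ in the element $j$. By Lemma \ref{Map} (3), the classes transform by
$$h\mapsto h+2\kappa_j\,,\qquad\kappa_j\mapsto-\kappa_j\,,\qquad\kappa_i\mapsto\kappa_i+24\kappa_j\quad(i\ne j)\,.$$
So $L$ keeps its shape, and its new degree is $L\cdot(h+2\kappa_j)<L\cdot h$. This proves the claim.

Let $f\in\Gamma$. Then $f^*h-h$ lies in the kernel of $\Pic(S)\to\Pic(C)$, which is $\bigoplus\Z\kappa_j$ by Proposition \ref{Data} (4). By the claim, $f$ is a word in the $c_j^{\pm1}$ followed by a linear map. That map fixes $C$ pointwise, so it is the identity.
\end{proof}

\section{Models with an anticanonical closed fiber}

Here we show that, if a rational surface has a suitable anticanonical reduction, then each of its morphisms to the plane can be read off on the anticanonical curve.

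Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field. A {\it model} of a surface $X$ over $K$ is a sequence of blow-ups along sections
$$\pi:\cX=\cX_N\to\cdots\to\cX_1\to\cX_0=\PP^2_R\,,$$
together with an identification of the generic fiber of $\cX$ with $X$. It gives a basis $h,e_1,\dots,e_N$ of $\Pic(\cX)=\Pic(X)$.

A {\it good model} is a model together with a smooth irreducible anticanonical curve $D$ on its closed fiber. Such a curve has genus one and maps isomorphically onto a smooth anticanonical curve at each stage, and every center meets the closed fiber on that curve. Two good models are {\it equivalent} if the identity of $X$ extends to an isomorphism between open neighborhoods of the two curves, carrying one curve to the other. Equivalent models have the same restriction map
$$r:\Pic(X)\to\Pic(D)\,.$$

\begin{lemma}\label{Swap}
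Let $\sigma\ne\sigma'$ be sections of a smooth projective family of surfaces $\cZ$ over $R$. Let $\cZ'$ be obtained by blowing up $\sigma$ and then the strict transform of $\sigma'$, and let $\cZ''$ be obtained in the opposite order. If $D$ is a smooth irreducible anticanonical curve on the closed fiber of $\cZ'$, then $\cZ'\dashrightarrow\cZ''$ is an open immersion near $D$, and the image of $D$ is anticanonical.
\end{lemma}

\begin{proof}
There is nothing to prove if the sections are disjoint. Otherwise, in suitable \'etale coordinates, their ideals are $(x,y)$ and $(x-a,y)$, with $a\ne0$ in the maximal ideal of $R$. The blow-up $\bar\cZ$ of the ideal $(y,x(x-a))$ has two charts,
$$y=ux(x-a)\qquad\text{and}\qquad x(x-a)=vy\,.$$
It is smooth over $R$ except at one point, where its closed fiber has a node. The schemes $\cZ'$ and $\cZ''$ are the blow-ups of $\bar\cZ$ in the ideals $(x,y)$ and $(x-a,y)$, which are invertible away from that point. Both closed fibers are the minimal resolution of the node. An irreducible anticanonical curve of genus one does not meet the exceptional $(-2)$-curve, and the lemma follows.
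\end{proof}

In a good model, the centers of all later blow-ups meet the closed fiber on the image of $D$. So Lemma \ref{Swap} lets us exchange two consecutive blow-ups whose centers are not infinitely near on the generic fiber, without changing a neighborhood of $D$.

\begin{proposition}\label{Noether}
Suppose that $X$ has a good model, and let $\rho:X\to\PP^2_K$ be a birational morphism. Then there is an equivalent good model whose projection to $\PP^2_R$ restricts to $\rho$, up to an element of ${\rm PGL}(3,K)$.
\end{proposition}

\begin{proof}
Write the nef class $L=\rho^*\mathcal O(1)$ as $dh-\sum m_ie_i$. We have to reach $d=1$, so assume $d>1$.

If $m_i<m_{i+1}$, then $e_i-e_{i+1}$ is not effective on $X$. The two centers are therefore not infinitely near on the generic fiber, and we may exchange them. So we may assume $m_1\ge m_2\ge\cdots\ge0$. Since $\sum m_i=3(d-1)$ and $\sum m_i^2=d^2-1$, Noether's inequality \cite[Chapter 7]{Do12} gives
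\begin{equation}\label{NI}
m_1+m_2+m_3>d\,.
\end{equation}

The scheme $\cX_1$ is a $\PP^1$-bundle over $\PP^1_R$. The elementary transformation at the second center presents $\cX_2$ as the blow-up of another $\PP^1$-bundle $\cZ$ along a section, with exceptional class $h-e_1-e_2$. By (\ref{NI}), the class $h-e_1-e_2-e_3$ is not effective on $X$. Hence we may exchange the two blow-ups in $\cX_3\to\cX_2\to\cZ$, obtaining $\cX_3'\to\cX_2'\to\cZ$.

A second elementary transformation presents $\cX_2'$ as the blow-up along a section of a $\PP^1$-bundle $\cX_1'$ over $\PP^1_R$. Its closed fiber is a Hirzebruch surface $\mathbf F_a$ with $a$ odd. That surface has a smooth irreducible anticanonical curve, so $a=1$. As the bundle $\mathcal O\oplus\mathcal O(1)$ on $\PP^1$ has no deformations, $\cX_1'$ is the blow-up of $\PP^2_R$ along a section. We have thus found an equivalent good model.

The new line class is the only class in $\Pic(\cX_2')$ of square $1$ and anticanonical degree $3$. Since $\Pic(\cX_2')$ is the orthogonal complement of $h-e_1-e_2$ in $\langle h,e_1,e_2,e_3\rangle$, this class is $2h-e_1-e_2-e_3$. The new degree of $L$ is $2d-m_1-m_2-m_3<d$, and we conclude by induction.
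\end{proof}

\section{The surfaces $X$ and $X_n$}

We return to the notation of Section 3 and prove Theorem \ref{main}.

For $i=1,2$, choose an algebraic direction $\xi_i\in\PP(T_i)$ which reduces modulo $5$ to the tangent direction of $\bar C$ at $\bar q_i$. This is a nonempty open condition, so we may also require that the slope of $\xi_i$ in the chosen basis has degree at least $3$ over $\Q$. Then
\begin{equation}\label{Stab}
\text{the only elements of ${\rm SL}(2,\Z)$ fixing $\xi_i$ are $\pm1$.}
\end{equation}

Blow up $S$ at $q_1$ and $q_2$. Let $Y$ be the further blow-up at $\xi_1$ and $\xi_2$, and let $Y_n$ be the further blow-up at $\xi_1$ and $\gamma_n\xi_2$. All the centers are defined over one number field $k_0$. Let $\eta\in C(k)$ be a point with first coordinate $t$, and define
$$X=\Bl_\eta Y\,,\qquad X_n=\Bl_\eta Y_n\,.$$
These surfaces are defined over $k_0(\eta)$. The surface $X_n$ is the blow-up of a fixed surface at the computable point $\gamma_n\xi_2$, so Theorem \ref{main} (1) holds.

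\begin{proposition}\label{Rigid}
Every isomorphism $f:X\to X_n$ defined over a finite extension of $k_0(\eta)$ satisfies $f_*e_\eta=e_\eta$.
\end{proposition}

\begin{proof}
The field $k_0(\eta)$ is the function field of $C$. The reduction $\bar C$, at the chosen place above $5$, defines a discrete valuation on it. Extend this valuation to a field of definition of $f$, and let $R$ be a ring as in Section 4 dominating the valuation ring. The point $\eta$ reduces to a generic point $\bar\eta$ of $\bar C$, which has infinite order. The reductions of $q_1,q_2$ and of the points of $\Sigma$ are defined over a finite field, so they are torsion points.

Blow up $\PP^2_R$ along the sections given by $q_1,\xi_1,q_2,\xi_2$, and then along those given by $\Sigma$ and $\eta$. The first four meet the closed fiber on the strict transform of $\bar C$ by construction. The others do so too, because they are sections of $C$ avoiding $\bar q_1$ and $\bar q_2$. We obtain a good model of $X$ with $D=\bar C$. Let $\sigma$ be the map which sends a divisor class on $\bar C$ to its sum in the group of points of $\bar C$, tensored with $\Q$. Then
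\begin{equation}\label{Period}
\sigma(r(L))=-(L\cdot e_\eta)\,\bar\eta\qquad\text{for all }L\in\Pic(X)\,.
\end{equation}

Apply Proposition \ref{Noether} to the composition of $f$ with the projection $X_n\to\PP^2$. Let $\pi':\cX'\to\PP^2_R$ be the resulting good model and $\lambda\in{\rm PGL}(3,K)$ the linear map which occurs. The curve $C'=f^{-1}(C)$ has genus one, so
$$-K_X\cdot C'=C'^2=8-16m<0\,.$$
The closure of $C'$ in $\cX'$ thus has negative degree on $D$, and therefore contains $D$. It follows that the closure of the cubic $\lambda(C)$ in $\PP^2_R$ has the smooth cubic $\pi'(D)$ as its closed fiber. A curve of genus one has at most one smooth proper model over $R$. So $\lambda:C\to\lambda(C)$ specializes to an isomorphism of curves
$$\alpha:\bar C\to\pi'(D)\simeq D=\bar C\,.$$

For $p\in\Sigma\cup\{\eta\}$, the class $f^*e_p$ is the exceptional class of the center of $\pi'$ lying over $\lambda(p)$. Computing $r$ in the model $\cX'$, we find
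\begin{equation}\label{Second}
r(f^*e_p)=\mathcal O(\alpha(\bar p))\,,\qquad r(f^*h)=\mathcal O(3\alpha(O))\,.
\end{equation}
Now $\alpha$ is a group automorphism followed by a translation. Hence, modulo torsion, $\alpha(\bar p)=\alpha(O)$ for $p\in\Sigma$, whereas $\alpha(\bar\eta)\ne\alpha(O)$. Write
$$f_*e_\eta=dh-\sum_{p\in\Sigma}m_pe_p-m_\eta e_\eta-\sum_{i=1}^4n_i\varepsilon_i\,,$$
where the $\varepsilon_i$ are the four exceptional classes over $q_1$ and $q_2$. We have $d=f^*h\cdot e_\eta$ and $m_p=f^*e_p\cdot e_\eta$ for $p\in\Sigma\cup\{\eta\}$. Comparing (\ref{Period}) with (\ref{Second}), we get an integer $a$ such that
$$m_p=a\quad(p\in\Sigma)\,,\qquad d=3a\,,\qquad m_\eta\ne a\,.$$
Taking the self-intersection gives
$$1=(16m-9)a^2+m_\eta^2+\sum n_i^2\,.$$
Thus $a=0$, $m_\eta=\pm1$ and all $n_i=0$. Since $f_*e_\eta$ is effective, it equals $e_\eta$.
\end{proof}

Since $H$ is not recursive, Theorem \ref{main} (2) is a consequence of the following statement.

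\begin{proposition}\label{Last}
The surfaces $X$ and $X_n$ are isomorphic over $k$ if and only if $n\in H$.
\end{proposition}

\begin{proof}
Let $n\in H$. By Lemma \ref{Group} (2) and Proposition \ref{Aut}, some $f\in\Gamma$ has $\Delta(f)=(1,\gamma_n)$. It lifts to an isomorphism $Y\to Y_n$. This isomorphism fixes $\eta\in C$, so it lifts to $X\to X_n$.

Conversely, suppose that $X\simeq X_n$. The scheme of isomorphisms is locally of finite type, so there is an isomorphism over a finite extension of $k_0(\eta)$. By Proposition \ref{Rigid}, it descends to an isomorphism $f:Y\to Y_n$ with $f(\eta)=\eta$.

The surface $Y$ has no nonzero vector fields, as $A_1$ consists of four points in general position. Hence the scheme of isomorphisms from $Y$ to $Y_n$ is \'etale over $\Qb$, and $f$ is defined over $\Qb$. But $\eta$ is a generic point of $C$ over $\Qb$. Therefore $f$ fixes $C$ pointwise.

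On both $Y$ and $Y_n$, the sum of the canonical class and $C$ is $\varepsilon_1+\dots+\varepsilon_4$. This class contains exactly one effective divisor, whose support is the exceptional locus over $S$. So $f$ descends to an element of $\Gamma$. By Proposition \ref{Aut}, it fixes $q_1$ and $q_2$, and its derivatives $(u,u')$ belong to $M$. They satisfy
$$u\xi_1=\xi_1\,,\qquad u'\xi_2=\gamma_n\xi_2\,.$$
The matrices $u,u',\gamma_n$ are congruent to $1$ modulo $\ell$, so (\ref{Stab}) gives $(u,u')=(1,\gamma_n)$. By Lemma \ref{Group} (3), $n\in H$.
\end{proof}

\begin{remark}
Theorem \ref{main} extends to smooth projective varieties of any fixed dimension $d\ge2$. One replaces $X_n$ by $X_n\times C^{d-2}$, from which $X_n$ is recovered as a fiber of the Albanese map.
\end{remark}

\begin{remark}\label{Final}
The point $\eta$ is the only center which is not algebraic, and our proof needs it. An algebraic point would reduce to a torsion point, and the equalities in the proof of Proposition \ref{Rigid} would become congruences. These do not exclude isomorphisms which move $C$. Our argument therefore leaves Problem \ref{Iso} open for smooth projective surfaces over $\Qb$.
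\end{remark}

\end{document}
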